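# The critical dimension of the biharmonic Alt–Caffarelli problem is five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal regularity of minimizers of $\int|\Delta u|^2+|\{u>0\}|$. In dimensions $n\le4$, local minimizers are $C^{1,1}$, and under Navier boundary conditions the free boundary is smooth. Both statements fail in every dimension $n\ge5$. There the sharp modulus of continuity of $\nabla u$ is $r\sqrt{\log(1/r)}$, and the singular set of a Navier minimizer has Hausdorff dimension at most $n-4$. The same threshold governs uniform second derivative bounds for minimizers of the associated singular perturbation problem.

## 1. Introduction

Dipierro, Karakhanyan and Valdinoci [DKV1, DKV2] introduced the functional
$$J(u)=\int_\Omega|\Delta u|^2\,dx+|\{u>0\}\cap\Omega|,\qquad\Omega\subset\mathbb R^n,$$
together with its combustion-type approximation
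$$J_\varepsilon(u)=\int_\Omega|\Delta u|^2+\mathcal B_\varepsilon(u)\,dx,\qquad \mathcal B_\varepsilon(s)=\int_0^{s/\varepsilon}\beta .$$
Here $\beta\ge0$ is smooth, is supported in $[0,1]$, and has integral one.

Let $\Omega$ be a smooth bounded domain and $u_0\in H^2(\Omega)$. A *Navier minimizer* minimizes among all $u\in H^2(\Omega)$ with $u-u_0\in H^1_0(\Omega)$. This is the setting of [DKV1, DKV2]. More generally, a *local minimizer* in an open set minimizes with respect to compactly supported $H^2$ perturbations. Local minimizers are $C^1$, and the *singular set* is
$$Z=\{u=0,\ \nabla u=0\}.$$

### Previous results

In every dimension, $\Delta u\in BMO_{\rm loc}$, so $u\in C^{1,\alpha}$ for all $\alpha<1$ [DKV1]. That paper points out that scaling suggests $C^{1,1}$ as the optimal regularity. It proves quadratic growth at those singular points where the free boundary stays away from zero sets of quadratic forms, and a monotonicity formula for $n=2$.

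In [DKV2], minimizers $u^\varepsilon$ of $J_\varepsilon$ are shown to converge to minimizers of $J$. A uniform bound on $\Delta u^\varepsilon$ is assumed there in order to pass a planar monotonicity formula to the limit. The counterexamples to uniform bounds in [DKV2] use nonlinearities that are not of the above form.

For $n=2$ and positive Navier data, Müller [M1, M2] proved that $Z=\emptyset$ and that $u$ and the free boundary are $C^{2,1}$. To our knowledge, for $n\ge3$ both the $C^{1,1}$ question and the regularity of the free boundary have remained open; see the account in [GM].

The two-sided problem, with $\{u\neq0\}$ in place of $\{u>0\}$, behaves differently [GM, LN]. De Philippis, Hirsch and Nahon [DHN] recently proved that its minimizers are $C^{1,1}$ in every dimension. Theorem C below shows that this is false for $J$.

### New results

**Theorem A (optimal regularity).** *Let $u\in H^2(B_1)$ be a local minimizer of $J$, and put $K=1+\|D^2u\|_{L^2(B_1)}$. There is $C=C(n)$ such that:*

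1. *If $n\le4$, then $\|D^2u\|_{L^\infty(B_{1/2})}\le CK$.*
2. *For every $n$ and all distinct $x,y\in B_{1/2}$,*
$$|\nabla u(x)-\nabla u(y)|\le C|x-y|\Big(K+\sqrt{\log(1/|x-y|)}\Big).$$

**Theorem B (free boundary).** *Let $u\not\equiv0$ be a Navier minimizer of $J$. Then $\Omega\cap\partial\{u>0\}=\{u=0\}$. Away from $Z$, this set is a $C^\infty$ hypersurface and $u$ is locally $C^{2,\alpha}$ for all $\alpha<1$. Moreover,*
$$Z=\emptyset\quad\text{if }n\le4,\qquad\qquad \dim_{\mathcal H}Z\le n-4\quad\text{if }n\ge5 .$$

**Theorem C (singular minimizers).** *Let $n\ge5$. There is a harmonic polynomial $u_0$ of degree two for which $J$ has a unique Navier minimizer $u$ in $B_1$, and as $x\to0$,*
$$u(x)=\sqrt{\log(1/|x|)}\,\Big(b_n(\gamma_n|x|^2-x_n^2)+o(|x|^2)\Big),\qquad \gamma_n=\frac1n\Big(1+\sqrt{\frac{2n-2}{n-2}}\Big),$$
*with $b_n>0$. Moreover $Z=\{0\}$ and $\Delta u(x)\to+\infty$ as $x\to0$. In particular $u\notin C^{1,1}$, and the modulus in Theorem A(2) is sharp.*

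**Corollary D (singular perturbation).** *Let $u^\varepsilon$ be Navier minimizers of $J_\varepsilon$ with a fixed datum $u_0\notin H^1_0(\Omega)$.*

1. *If $n\le4$, then $\limsup_{\varepsilon\to0}\|u^\varepsilon\|_{C^{2,\alpha}(\Omega')}<\infty$ for all $\Omega'\Subset\Omega$ and $\alpha<1$.*
2. *If $n\ge5$, $\Omega=B_1$ and $u_0$ is as in Theorem C, then $\|\Delta u^\varepsilon\|_{L^\infty(B_r)}\to\infty$ for every $r\in(0,1)$.*

Cylinders over the five-dimensional example are local minimizers with $\dim_{\mathcal H}Z=n-5$. We do not know whether $n-4$ can be lowered to $n-5$ in Theorem B.

### Method

We use no Weiss-type monotonicity formula. Suppose the mean of $\Delta u$ on a ball is a large number $\ell$. We show that the Hessian then has two eigenvalues of order $\ell$, and stays nearly constant over about $\ell^2$ dyadic scales.

On planes parallel to the corresponding eigenvectors, the area of $\{u\le s\}$ has a corner at the minimum value of $s$. This corner destabilizes $u$, and minimality therefore bounds the measure of the set of planes whose minimum is close to zero. In $\mathbb R^4$, a logarithmic cutoff spread over all $\ell^2$ scales makes this bound scale invariant, and that prevents the Hessian from growing. For $n\ge5$, Rellich's inequality instead makes a conical singularity minimizing.

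Several ideas come from earlier work. The kernel inequality (2.6) is from the biharmonic obstacle problem [F, CF]. From the unstable obstacle problem we borrow the exclusion of singularities by instability [MW], a fixed point argument normalized by $u(0)=0$ [AW], and the tracking of a quadratic polynomial across scales [ASW].

Constants $c,C>0$ depend only on $n$ unless indicated otherwise, and $X\asymp Y$ means $cY\le X\le CY$.

## 2. Growth of the Hessian

Local minimality means that for every compactly supported $\phi\in H^2$,
$$0\le\int|\Delta\phi|^2+2\int\Delta u\,\Delta\phi+\int\big(1_{\{u+\phi>0\}}-1_{\{u>0\}}\big).\tag{2.1}$$
It is preserved by the scaling $u\mapsto r^{-2}u(x+r\,\cdot)$. It is also preserved by adding a dummy variable $t$, because $\int|\Delta\phi|^2\ge\int|\Delta_x\phi|^2$ and $\int\Delta u\,\partial_t^2\phi=0$. **In statements about local minimizers we therefore assume $n\ge4$.**

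Take $\phi=-t\eta$ with $\eta\ge0$ and let $t\downarrow0$. This shows that $\mu=-2\Delta^2u$ is a nonnegative measure, so $\Delta u$ is superharmonic. Adding (2.1) for $\phi$ and $-\phi$ gives
$$|\{0<u\le\phi\}|-|\{-\phi<u\le0\}|\le2\int|\Delta\phi|^2\qquad(\phi\ge0).\tag{2.2}$$

Let $A(x,r)$ be the mean of $D^2u$ over $B_r(x)$, with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. Put
$$\Lambda(x,r)=\operatorname{tr}A(x,r),\qquad E(x,r)^2=\frac1{|B_r|}\int_{B_r(x)}|D^2u-A(x,r)|^2 .$$
The function $\Lambda(x,r)$ is continuous and nonincreasing in $r$. Its limit $\Lambda(x,0+)$ is the lower semicontinuous representative of $\Delta u$. By Cauchy–Schwarz,
$$|A(y,\rho)-A(x,r)|\le(r/\rho)^{n/2}E(x,r)\qquad\text{if }B_\rho(y)\subset B_r(x).\tag{2.3}$$
Suppose that $E\le E_0$ on all balls contained in $B_{2r}(x)$. By (2.3) and the John–Nirenberg and Morrey inequalities, $u\in C^{1,\alpha}(\overline B_r(x))$ for all $\alpha<1$, and for $|y-x|\le r$ and $\rho\le r$,
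$$\begin{aligned}|A(y,\rho)-A(x,r)|&\le CE_0\big(1+\log(r/\rho)\big),\\ |\nabla u(y)-\nabla u(x)-A(x,r)(y-x)|&\le CE_0r.\end{aligned}\tag{2.4}$$

**Lemma 2.1.** *Let $u$ be a local minimizer near $\overline B_r(x)$, and let $0<\tau\le\frac12$. Then*
$$E(x,\tau r)\le C\tau E(x,r)+C_\tau b$$
*for each of the following choices of $b$:*

1. *$b=1$;*
2. *$b=r/a$, if $\partial_\omega u\ge a>0$ in $B_r(x)$ for a unit vector $\omega$;*
3. *$b=1/\lambda_2$, if $\lambda_2=\lambda_2(A(x,r))>0$.*

*Proof.* Rescale to $B_1$ and write $E=E(0,1)$. Let $w\in H^2_0(B_1)$ make $u+w$ biharmonic. Interior estimates for $u+w$ give
$$E(0,\tau)\le C\tau E+C\tau^{-n/2}\|D^2w\|_2 .$$
Since $\int\Delta u\,\Delta w=-\int|\Delta w|^2$, inequality (2.1) gives
$$\|D^2w\|_2^2=\|\Delta w\|_2^2\le|B_1\cap\{|u|\le|w|\}|.$$
This proves case 1.

In case 2, the set on the right meets each line parallel to $\omega$ in length at most $2a^{-1}\sup|w|$, where the supremum is over that line. The one-dimensional Sobolev inequality gives $\|D^2w\|_2^2\le Ca^{-1}\|D^2w\|_2$, as required.

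In case 3, choose a quadratic polynomial $P$ with Hessian $A(0,1)$ and $\|u-P\|_{H^2(B_1)}\le CE$. Extend $u-P$ to a function $g$ with $\|g\|_{H^2(\mathbb R^n)}\le CE$. On the set in question, $|P|\le|g|+|w|$. On each plane parallel to the first two eigenvectors, $\{|P|\le t\}$ has area at most $4\pi t/\lambda_2$. Apply $H^2(\mathbb R^2)\subset L^\infty$ on each such plane meeting $B_1$ and integrate. This gives
$$\|D^2w\|_2^2\le C\lambda_2^{-1}\big(E+\|D^2w\|_2\big).$$
Young's inequality finishes the proof. ∎

Iterating case 1 gives $D^2u\in BMO_{\rm loc}$, so $u\in C^{1,\alpha}_{\rm loc}$. By (2.1), $u$ is then biharmonic in $\{u\ne0\}$. Iterating case 2 and applying Campanato's theorem, we find that if $\partial_\omega u\ge a>0$ in $B_r(x)$, then $u\in C^{2,\alpha}(B_{r/2}(x))$ for all $\alpha<1$, and
$$|D^2u(x)-A(x,r)|\le C\big(E(x,r)+r/a\big).\tag{2.5}$$

Let $\Gamma=c_n|x|^{2-n}$ be the fundamental solution of $-\Delta$. Let $\Phi$ be the multiple of $|x|^{4-n}$ (of $\log|x|$ if $n=4$) with $\nabla\Phi=\frac12\Gamma x$. Then $\Delta\Phi=\Gamma$ and
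$$D^2\Phi=\tfrac12\Gamma\Big(I-(n-2)\frac{x\otimes x}{|x|^2}\Big)\le\tfrac12(\Delta\Phi)I.\tag{2.6}$$

**Lemma 2.2.** *Let $u$ and $K$ be as in Theorem A. There is $C_0$ such that the following hold for $x\in B_{3/4}$ and $0<r\le R\le\frac18$. In (a) and (b), $A,\Lambda,E$ are evaluated at $(x,r)$.*

*(a) $A\le(\frac12\Lambda+CK)I$, $\ |A|\le C(\Lambda_++K)$, and $E\le CK$.*

*(b) If $\Lambda\ge C_0K$, then $|A|\le C\Lambda$, $\ \lambda_2(A)\ge c\Lambda$, and $E\le C/\Lambda$.*

*(c) The function $\tilde\Lambda=\max(\Lambda,C_0K)$ satisfies*
$$\tilde\Lambda(x,r)^2\le\tilde\Lambda(x,R)^2+C\big(1+\log(R/r)\big).$$
*In particular, $\tilde\Lambda(x,r)^2\le CK^2+C\log(1/r)$.*

*Proof.* (a) Let $\mu'$ be the restriction of $\mu$ to $B_{15/16}$. Testing with a cutoff shows that its mass is at most $CK$. The function $h=u-\frac12\Phi*\mu'$ is biharmonic in $B_{15/16}$, and $\|D^2h\|_{L^1(B_{15/16})}\le CK$. Hence $|D^2h|\le CK$ in $B_{7/8}$, and (2.6) gives the first inequality. The second follows from the first, because $\Lambda\ge\Lambda(x,\frac18)\ge-CK$.

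Fix $\tau$ so that $C\tau\le\frac12$ in Lemma 2.1. Write $r=r_j$, where $r_i=\tau^ir_0$ and $r_0\in(\tau/8,1/8]$. Let $E_i,\Lambda_i$ be the values at $(x,r_i)$. Case 1 of Lemma 2.1 gives $E_i\le C+CK2^{-i}$, which proves the third inequality.

(b) By the last bound and (2.3), there is $C'$ such that
$$\Lambda_j\le C'(K+j),\qquad \Lambda_j-\Lambda_i\le C'(K+j-i)\quad(i\le j).$$
Put $k=\lfloor\Lambda/(4C')\rfloor$. If $C_0$ is large, then $k\le j$, and $\Lambda_i\ge\Lambda/2$ for $j-k\le i\le j$. At these scales (a) gives
$$(n-1)\lambda_2\ge\Lambda_i-\lambda_1\ge\tfrac12\Lambda_i-CK\ge\Lambda/8 .$$
Case 3 of Lemma 2.1 now yields $E_j\le CK2^{-k}+C/\Lambda$. This is at most $C/\Lambda$, since $K\le\Lambda$. The bound on $|A|$ follows from (a).

(c) It suffices to treat the case $R\le2r$ and $\Lambda(x,r)>C_0K$. Decreasing $R$ without changing $\tilde\Lambda(x,R)$, we may assume $\Lambda(x,R)\ge C_0K$. Then (2.3) and (b) give $\Lambda(x,r)\le\Lambda(x,R)+C/\Lambda(x,R)$. Square this inequality. ∎

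*Proof of Theorem A(2).* Lemma 2.2 gives $|A(x,r)|\le C(K+\sqrt{\log(1/r)})$. For $|x-y|\le\frac1{16}$, apply (2.4) with $r=|x-y|$. For larger distances, subdivide the segment from $x$ to $y$. ∎

## 3. The main estimate

We keep $u$ and $K$ as in Theorem A. This section uses a small constant $\kappa=\kappa(n)$ and a large constant $C_1=C_1(n,\kappa)$. The constants appearing before Proposition 3.2 do not depend on $\kappa$.

Let $x_0\in B_{1/2}$ and $R\le\frac18$ satisfy $\ell:=\Lambda(x_0,R)\ge C_1K$. Set
$$v(y)=\frac{u(x_0+Ry)}{\ell R^2},\qquad\delta=\ell^{-2},\qquad L=\kappa/\delta,\qquad s_*=e^{-L}.$$
Taking $C_1$ large makes $L$ large. By Lemma 2.2(c), it also makes $R$ small and gives $\Lambda(x_0,20R)\ge\ell/2$. By (2.3), Lemma 2.2(b) and monotonicity, $\Lambda(x,\rho)\ge\ell/4$ whenever $|x-x_0|\le10R$ and $\rho\le10R$.

Write $A_v,E_v$ for the quantities associated with $v$, and put $A_0=A_v(0,1)$. Lemma 2.2(b) shows that $E_v\le C\delta$ on all balls contained in $B_{10}$. By (2.4),
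$$|A_v(y,\rho)-A_0|\le C\kappa\qquad(y\in B_2,\ s_*\le\rho\le4),\tag{3.1}$$
$$|\nabla v(y')-\nabla v(y)-A_0(y'-y)|\le C\kappa(|y'-y|+s_*)\qquad(y,y'\in B_2).\tag{3.2}$$
Also $|A_0|\le C$ and $\lambda_2(A_0)\ge c$. Rotate coordinates and write $y=(\xi,z)\in\mathbb R^2\times\mathbb R^{n-2}$, where the $\xi$-plane is spanned by the first two eigenvectors of $A_0$.

Call $y_0=(\xi_0,z_0)\in B_1$ *almost singular* if $|v(y_0)|+|\nabla v(y_0)|^2\le s_*$. For such a point and small $\kappa$, integrating (3.2) gives
$$c|\xi-\xi_0|^2-C(|z-z_0|^2+s_*)\le v(y)\le C(|y-y_0|^2+s_*)\qquad(y\in B_2).\tag{3.3}$$

**For the rest of this section, assume that the origin is almost singular.** By (3.3) there is $M\ge1$ with the following property. Put $r_1=1/(4M)$. If $|z|\le r_1$, $|\xi|\le\frac32$ and $s_*\le s\le r_1^2$, then
$$v(\xi,z)\le\max\{s,v(0,z)\}\quad\Longrightarrow\quad|\xi|^2\le M^2(|z|^2+s)<\tfrac14 .\tag{3.4}$$
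For $|z|\le r_1$, and with $\xi$ ranging over $|\xi|\le\frac32$, define
$$f(z)=\min_\xi v(\xi,z),$$
$$W(z,\sigma)=|\{\xi:0<v(\xi,z)\le\sigma\}|-|\{\xi:-\sigma<v(\xi,z)\le0\}|.$$

**Lemma 3.1.** *For $|z|\le r_1$ and $0<\sigma\le r_1^2$, we have $|W(z,\sigma)|\le C\sigma+Cs_*^2$ and*
$$W(z,\sigma)\ge c\big(\sigma-|f(z)|\big)_+-C\delta\frac{\sigma^2}{|f(z)|+\sigma}-Cs_*^2 .$$

*Proof.* Let $y_0=(\xi_0,z)$ realize the minimum $f(z)$. By (3.4), $|\xi_0|<\frac12$, so $\nabla_\xi v(y_0)=0$. Fix a unit vector $\theta$ in the $\xi$-plane and put $g(\rho)=v(y_0+\rho\theta)$ for $0\le\rho\le1$. By (3.4), $g(1)>\sigma$, and the sets defining $W$ lie in the unit disc centred at $\xi_0$.

For $\rho\le s_*$, (3.2) gives $|g(\rho)-f(z)|\le Cs_*^2$. For $\rho\ge s_*$, it gives $\partial_\theta v\asymp\rho$ on the ball $B_{c\rho}(y_0+\rho\theta)$. Apply (2.5) on this ball to the local minimizer $\ell v$, with $a=c\ell\rho$. Together with (2.4), this yields
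$$g''(\rho)=\theta\cdot A_v(y_0,\rho)\theta+O(\delta).$$
By (2.4), $g'(\rho)/\rho$ has the same expansion. Hence $|g''-g'/\rho|\le C\delta$.

Use the variable $t=\rho^2/2$, in which the area element is $dt\,d\theta$. The function $G(t)=g(\rho)$ satisfies
$$c\le G'\le C,\qquad|G''|\le C\delta/t\qquad\text{on }[s_*^2/2,\,1/2].$$
Let $\tilde G$ agree with $G$ on this interval, and continue it to $[0,\infty)$ by its tangent lines at the two endpoints. Then $\tilde f:=\tilde G(0)=f(z)+O(s_*^2)$. Let $V$ be the inverse of $\tilde G-\tilde f$, extended by zero to $(-\infty,0]$. On $(0,\infty)$ it is $C^1$ and piecewise $C^2$, with
$$c\le V'(h)\le C,\qquad |V''(h)|\le C\delta/h .$$
Up to an error $O(s_*^2)$, the contribution of the ray $\theta$ to $W(z,\sigma)$ is
$$T=V(-\tilde f+\sigma)-2V(-\tilde f)+V(-\tilde f-\sigma).$$
Clearly $|T|\le C\sigma$. For the lower bound there are three cases.

- If $\tilde f\ge2\sigma$, then $T=0$.
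- If $\tilde f\le-2\sigma$, the bound on $V''$ gives $|T|\le C\delta\sigma^2/|\tilde f|$.
- If $|\tilde f|<2\sigma$, put $a=V'(3\sigma)$. On $(0,3\sigma]$ we have $|V'(h)-a|\le C\delta\log(3\sigma/h)$. Hence $|V(h)-ah_+|\le C\delta\sigma$ for $h\le3\sigma$, and so $T\ge a(\sigma-|\tilde f|)_+-C\delta\sigma$.

In all cases,
$$T\ge c(\sigma-|\tilde f|)_+-C\delta\frac{\sigma^2}{|\tilde f|+\sigma}.$$
The right side is $C$-Lipschitz in $\tilde f$. Replace $\tilde f$ by $f(z)$ and integrate in $\theta$. ∎

**Proposition 3.2.** *If $\kappa=\kappa(n)$ is fixed small enough, then for all $s\ge s_*$,*
$$|\{z:|z|\le r_1/2,\ |f(z)|\le s\}|\le Cs/\delta .\tag{3.5}$$
*If $n=4$, then also*
$$|\{z:|z|\le s_*^{1/4},\ |f(z)|\le s\}|\le Cs.\tag{3.6}$$

*Proof.* **Step 1: test functions.** Applying (2.2) to $\ell v$ gives
$$|\{0<v\le\phi\}|-|\{-\phi<v\le0\}|\le\frac2\delta\int|\Delta\phi|^2\qquad(\phi\ge0).\tag{3.7}$$
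For each of the two estimates we find a function $\psi(z)\in[0,1]$, supported in $|z|\le r_1$ and equal to one on the ball in question, such that
$$\int W(z,s\psi(z))\,dz\le\mathcal Es^2\qquad(s_*\le s\le r_1^2).\tag{3.8}$$
Here $\mathcal E=C/\delta$ for (3.5), and $\mathcal E=C/\kappa$ for (3.6).

For (3.5), take a standard cutoff $\psi$ and $\phi=s\psi(z)\eta(\xi)$. Here $0\le\eta\le1$ is a cutoff supported in the unit disc and equal to one for $|\xi|\le\frac12$. By (3.4), the left sides of (3.7) and (3.8) coincide.

For (3.6), fix smooth functions $\Psi,\chi$ with values in $[0,1]$ such that

- $\Psi=0$ on $(-\infty,\frac14]$ and $\Psi=1$ on $[\frac12,\infty)$;
- $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

Put $\psi(z)=\Psi(-L^{-1}\log|z|^2)$ and $\phi=s\Psi(-L^{-1}\log Q)$, where
$$Q=|z|^2+s\,\chi\Big(\frac{|z|^2}s\Big)+|\xi|^2\Big[1-\chi\Big(\frac{|\xi|^2}{M^2(|z|^2+s)}\Big)\Big].$$
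We have $Q\asymp|y|^2+s$, $|\nabla Q|\le CQ^{1/2}$ and $|D^2Q|\le C$. Thus $\phi$ is supported in $B_{r_1}$. Since $n=4$ and $\log(1/s)\le L$,
$$\frac2\delta\int|\Delta\phi|^2\le\frac{Cs^2}{\delta L^2}\int_{B_1}\frac{dy}{(|y|^2+s)^2}\le\frac{Cs^2}{\delta L}=\frac{Cs^2}\kappa .$$
By (3.4), $\phi(\xi,z)=\phi(0,z)$ wherever $v\le s$. The left side of (3.7) is therefore $\int W(z,\phi(0,z))\,dz$. Moreover $\phi(0,z)=s\psi(z)$ for $|z|^2\ge2s$. On the remaining disc, which has area $2\pi s$, both integrands are $O(s)$ by Lemma 3.1. This proves (3.8).

**Step 2: absorption.** On $\{\psi>0\}$ define $d\nu=\psi\,dz$ and $F=|f|/\psi$. Put
$$m(t)=\frac{\nu(\{F\le t\})}t,\qquad m^*=\sup_{t\ge s_*}m(t).$$
Since $m(t)\le C/t$, the supremum is finite. Insert Lemma 3.1 with $\sigma=s\psi(z)$ into (3.8) and divide by $s^2$. For $s_*\le s\le r_1^2$ we obtain
$$m(s/2)\le C\mathcal E+C\delta\int\frac{d\nu}{F+s}.$$
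Furthermore,
$$\int\frac{d\nu}{F+s}=\int_0^\infty\frac{\nu(\{F\le t\})}{(t+s)^2}\,dt\le m(s)+\int_s^\infty m(t)\frac{dt}t\le(1+L)m^*+C .$$
Also $m(t)\le C$ for $t\ge r_1^2/2$. Since $\delta(1+L)\le2\kappa$, we conclude that
$$m^*\le C\mathcal E+C\kappa m^*,$$
with $C$ independent of $\kappa$. For small $\kappa$ this gives $m^*\le C\mathcal E$, which proves both estimates. ∎

## 4. The $C^{1,1}$ estimate for $n\le4$

It suffices to treat $n=4$.

**Lemma 4.1.** *There is $C_2$ with the following property. If $x_0\in B_{1/2}$, $r\le\frac18$ and*
$$\Lambda(x_0,r)\ge C_2K,\qquad|u(x_0)|\le Kr^2,\qquad|\nabla u(x_0)|\le Kr,$$
*then $u>0$ on $\partial B_r(x_0)$.*

*Proof.* Otherwise there is a sequence of counterexamples for which $\ell':=\Lambda(x_0,r)$ satisfies $\ell'/K\to\infty$. We omit the index.

By Lemma 2.2(c), $\log(1/r)\ge c\ell'^2$. If $\kappa$ was fixed small enough, it follows that $\bar R:=re^{\kappa\ell'^2/2}\le\sqrt r$. By Lemma 2.2(c) again, $\ell'/2\le\Lambda(x_0,R)\le\ell'$ for $r\le R\le\bar R$. The intermediate value theorem gives $R$ in this range with
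$$2\log(R/r)=\kappa\Lambda(x_0,R)^2 .$$
Apply Section 3 with this $R$. Then $s_*=(r/R)^2$, and the origin is almost singular because $K/\ell\to0$.

Since $\delta\to0$, (2.4) shows that along a subsequence
$$s_*^{-1}v(\sqrt{s_*}\,y)=\frac{u(x_0+ry)}{\ell r^2}\longrightarrow p(y)=\tfrac12\,y\cdot A_\infty y$$
locally uniformly, where $A_\infty=\lim A(x_0,r)/\ell$ in the rotated coordinates. By (3.1), $p$ is positive definite on the $\xi$-plane. By (3.4) with $s=s_*$, the rescaled minimum points on each fixed slice stay bounded. Therefore
$$s_*^{-1}f(\sqrt{s_*}\,z)\to q(z):=\min_\xi p(\xi,z)\qquad(z\in\mathbb R^2).$$
Now (3.6) with $s=s_*$ and Fatou's lemma give
$$|\{z\in\mathbb R^2:|q(z)|<1\}|<\infty .$$
For a degenerate or indefinite quadratic form on $\mathbb R^2$ this area is infinite. Hence $q$ is definite.

Lemma 2.2(a) gives $A_\infty\le\frac12(\operatorname{tr}A_\infty)I$. The eigenvalues of $A_\infty$ thus satisfy $\lambda_1+\lambda_2\le\operatorname{tr}A_\infty$. So $\lambda_3+\lambda_4\ge0$, and in particular $\lambda_3\ge0$. If $q$ were negative definite, then $p$ would be negative definite on the two-dimensional subspace of slice minimum points, forcing $\lambda_3<0$.

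So $q$ is positive definite, and hence so is $p$. Then $u>0$ on $\partial B_r(x_0)$ far enough along the sequence, a contradiction. ∎

*Proof of Theorem A(1).* Fix $x\in B_{1/2}$. By Lemma 2.2(a), it suffices to prove $\Lambda(x,0+)\le CK$. Enlarge $C_2$ so that $\Lambda(x,\frac1{16})<C_2K$. We may assume that $\Lambda(x,\bar r)=C_2K$ for some $\bar r<\frac1{16}$, since otherwise we are done. Put
$$r_0=\min\Big\{\bar r,\ \max\big(\sqrt{|u(x)|/K},\ |\nabla u(x)|/K\big)\Big\}.$$
By Lemma 4.1, $u>0$ on the annulus $r_0<|y-x|<\bar r$, so $\mu$ vanishes there.

Testing $\mu=-2\Delta(\Delta u-\Lambda(x,2\rho))$ with a cutoff gives
$$\mu(\overline B_\rho(x))\le C\rho^2E(x,2\rho)\le CK\rho^2\qquad(\rho\le\tfrac1{16}).$$
Hence $\mu(B_r(x))\le CKr_0^2$ for $r_0<r<\bar r$. The mean value formula for superharmonic functions gives $-\partial_r\Lambda(x,r)\le Cr^{-3}\mu(B_r(x))$. Integrating, we get $\Lambda(x,r_0+)\le CK$. If $r_0=0$, this finishes the proof.

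If $r_0>0$, then $|A(x,r_0)|\le CK$. By (2.4), for $\rho=cr_0$ with $c$ small,
$$|A(x,\rho)|\le CK,\qquad|\nabla u-\nabla u(x)|\le Kr_0/2\quad\text{in }B_\rho(x).$$
If $|\nabla u(x)|\ge Kr_0$, then (2.5) gives $|D^2u(x)|\le CK$. Otherwise $|u(x)|\ge Kr_0^2$, and $u$ has no zero in $B_\rho(x)$. It is then biharmonic there, and interior estimates give the same bound. ∎

## 5. Proof of Theorem B

### Positivity of the Laplacian

Let $0\le g\in C_c^\infty(\Omega)$, and solve $\Delta\phi=g$ with $\phi=0$ on $\partial\Omega$. Then $\phi\le0$. Comparing $u$ with $u+t\phi$ as $t\downarrow0$ gives $\int g\,\Delta u\ge0$, so $\Delta u\ge0$, as in [M1]. By the strong minimum principle, either $u$ is harmonic or $\Lambda(x,0+)>0$ everywhere.

Suppose $u\not\equiv0$ is harmonic and has a zero. Then it changes sign in a small ball. Let $\eta\ge0$ be a cutoff equal to one on this ball. Since $u$ is Lipschitz there, $|\{0<u<t\eta\}|$ is at least a positive multiple of $t$ for small $t$. But (2.1) bounds this measure by $t^2\int|\Delta\eta|^2$, a contradiction. So in the harmonic case $u$ has no zeros and there is nothing to prove.

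From now on we use only that $u$ is a local minimizer with $\Lambda(x,0+)>0$ everywhere. We may therefore assume $n\ge4$. By the maximum principle, every zero of $u$ lies in $\partial\{u>0\}$.

### Singular points with $\Lambda(x_0,0+)<\infty$

Let $x_0\in Z$ and $\ell=\Lambda(x_0,0+)\in(0,\infty)$. By Lemma 2.2(a) and the estimates (2.4), the functions $u_r=r^{-2}u(x_0+r\,\cdot)$ have uniformly quadratic growth and are locally equi-Lipschitz. Near $x_0$ we have $\Delta u\ge\ell-o(1)$, while its means on balls centred at $x_0$ are at most $\ell$. So $\Delta u_r\to\ell$ in $L^1_{\rm loc}$.

By Liouville's theorem, every subsequential limit $p$ of $u_r$ is a quadratic form with $\Delta p=\ell>0$. By (2.1) and Fatou's lemma,
$$|\{0<p<t\eta\}|\le t^2\int|\Delta\eta|^2\qquad(t>0,\ 0\le\eta\in C_c^\infty).\tag{5.1}$$
As above, $p$ cannot change sign. Thus $p\ge0$, and $p>0$ almost everywhere.

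Suppose $p$ has rank at most four. Choose coordinates $(y',y'')\in\mathbb R^4\times\mathbb R^{n-4}$ with $p\le\ell|y'|^2$. Take $\eta=\eta_1(y')\eta_2(y'')$, where $\eta_2$ is a fixed cutoff and $\eta_1=1$ near $0$. For small $t$, the left side of (5.1) is at least $ct^2/\ell^2$, with $c$ independent of $\eta_1$. But a logarithmic cutoff makes $\|\eta_1\|_{H^2(\mathbb R^4)}$ arbitrarily small, contradicting (5.1). Hence
$$\text{every blow-up limit is nonnegative and has rank at least five.}\tag{5.2}$$
When $n=4$, Theorem A(1) shows that $\Lambda(x,0+)$ is finite everywhere. So (5.2) proves that $Z=\emptyset$ for $n\le4$.

### The dimension bound

Let $n\ge5$ and $d>n-4$. We use the following covering principle, which follows by iteration. Suppose there is $t_0>0$ such that, for every $x\in S$ and $t\le t_0$, the set $S\cap B_t(x)$ can be covered by balls centred in $S$ whose radii satisfy $\sum t_i^d\le t^d/2$. Then $\mathcal H^d(S)=0$.

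First consider the points $x_0\in Z$ with $\Lambda(x_0,0+)<\infty$. Fix a small $\epsilon>0$. By (5.2) and compactness, for all sufficiently small $t$ the set $Z\cap B_t(x_0)$ lies within distance $\epsilon t$ of an $(n-5)$-plane. Let $S_k$ be the set of such points for which this holds for all $t\le1/k$. For $x\in S_k$ and $t\le1/k$, the set $S_k\cap B_t(x)$ is covered by $C\epsilon^{5-n}$ balls of radius $\epsilon t$ centred in $S_k$. Choosing $\epsilon$ with $C\epsilon^{d+5-n}\le\frac12$ gives $\mathcal H^d(S_k)=0$ for every $k$.

Next consider a point of $Z$ where $\Lambda(\cdot,0+)=\infty$. Rescale so that it is the origin and $B_1\Subset\Omega$. Given a large $\ell_0$, lower semicontinuity provides $R_0\in(0,\frac18)$ such that $\Delta u\ge\ell_0$ in $B_{2R_0}$. Put $S=Z\cap B_{R_0}$. Section 3 applies at every $x_0\in S$ and every $R\le R_0$, with $\ell\ge\ell_0$.

In the coordinates of that section, put $\rho=\sqrt{s_*}$. Choose a maximal $\rho$-separated family $y_i=(\xi_i,z_i)$, $1\le i\le k$, in the part of the rescaled set $S$ that lies in $B_{r_1/4}$. Each $y_i$ is almost singular, so (3.3) gives two facts:

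- $|f|\le Cs_*$ on $\{|z-z_i|<\rho\}$.
- If $|z_i-z_j|\le2\rho$, then $|y_i-y_j|\le C\rho$. Thus the balls $\{|z-z_i|<\rho\}$ have bounded overlap.

By (3.5), $k\rho^{n-2}\le C\ell^2\rho^2$. Hence, if $\ell_0$ is large enough,
$$k\rho^d\le C\ell^2\exp\big(-\tfrac12\kappa\ell^2(d+4-n)\big)\le\tfrac12(r_1/4)^d .$$
The covering principle gives $\mathcal H^d(S)=0$. Countably many sets of these two kinds cover $Z$, so $\dim_{\mathcal H}Z\le n-4$.

### Smoothness away from $Z$

The $C^{2,\alpha}$ regularity was proved along with (2.5). Near a zero where $\partial_nu>0$, define the partial hodograph transform $w\in C^{2,\alpha}$ by $u(y',w(y))=y_n$. Then $\Delta u=-a^{ij}(\nabla w)w_{ij}$, where $(a^{ij})$ is smooth and positive definite. The function $w$ is a critical point of
$$\int w_n\big(a^{ij}(\nabla w)w_{ij}\big)^2\,dy+\int_{\{y_n>0\}}w_n\,dy .$$
The first variation of the second term is independent of $w$ and invariant under translations in $y'$. So difference quotients of $w$ in $y'$ solve linear homogeneous fourth order equations in divergence form. These equations are uniformly elliptic and have uniformly $C^\alpha$ coefficients.

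The interior Schauder estimates [ADN] give $\partial_{y'}w\in C^{2,\alpha}$. By induction, all tangential derivatives of $w$ are $C^{2,\alpha}$. The free boundary $x_n=w(x',0)$ is therefore $C^\infty$. ∎

## 6. Proof of Theorem C

Let $n\ge5$. Write $r=|x|=e^{-t}$ and $\vartheta=|x_n|/|x|$. In the coordinates $x=r(\sqrt{1-\vartheta^2}\,\omega,\pm\vartheta)$ with $\omega\in S^{n-2}$,
$$dx=r^{n-1}j(\vartheta)\,dr\,d\vartheta\,d\omega,\qquad j(\vartheta)=(1-\vartheta^2)^{(n-3)/2}.$$
Fix the intervals $I_0=[\frac1{2\sqrt n},0.95]$ and $I_1=[\frac1{4\sqrt n},0.99]$. Let $N$ be large. All constants below are independent of $N$.

We use an elementary potential estimate, which follows from $|D^k\Phi|\le C|x|^{4-n-k}$ by summing over dyadic annuli.

**(P)** If a compactly supported measure $\nu$ satisfies $\nu(B_\rho(x))\le M_0\rho^{n-1}$ for all balls, then $\Phi*\nu\in C^{2,\alpha}_{\rm loc}$ for all $\alpha<1$. The local bounds depend on $\nu$ only through $M_0$ and the size of its support.

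### Step 1: a linear problem

Let $\mathcal K$ be the set of continuous maps $(g,m):[0,\infty)\to I_0\times[0,1]$. It is a closed convex subset of $C([0,\infty);\mathbb R^2)$, with the topology of locally uniform convergence. To $(g,m)\in\mathcal K$ associate the measure $\mu$ on $B_1$ given by
$$\int\phi\,d\mu=\int_0^1r^{n-3}m(t)\,\langle\phi\rangle(r,g(t))\,dr,$$
where $\langle\phi\rangle(r,\vartheta)$ is the mean of $\phi$ over $\omega$ and the sign $\pm$. Whatever the regularity of $g$,
$$\mu(B_\rho)\le\rho^{n-2},\qquad\mu(B_\rho(x))\le C\rho^{n-1}/|x|\quad\text{for }\rho\le|x|/2.\tag{6.1}$$
Thus $\Phi*\mu$ is continuous. By (P), it is bounded in $C^{2,1/2}_{\rm loc}(\mathbb R^n\setminus\{0\})$, uniformly over $\mathcal K$.

Let $U$ solve $2\Delta^2U=-\mu$ in $B_1$, with $U=\Delta U=0$ on $\partial B_1$. Then $U=\frac12\Phi*\mu+h$, where $h$ is biharmonic. Boundary estimates for the Laplacian, applied first to $\Delta h$ and then to $h$, give $\|h\|_{C^{2,1/2}(\overline B_1)}\le C$. Define
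$$u=N(|x|^2-nx_n^2)+U-U(0),$$
$$p_t(x)=N(|x|^2-nx_n^2)+\frac14\int_{|y|>e^{-t}}x\cdot D^2\Phi(y)x\,d\mu(y).$$
By symmetry, $u$ depends only on $(r,\vartheta)$, and $p_t=a(t)|x|^2-b(t)x_n^2$. We have $a(0)=N$ and $b(0)=nN$. Averaging (2.6) gives
$$\dot a=k_nm\big(1+(n-2)g^2\big),\qquad\dot b=k_nm\,(n-2)(ng^2-1),\qquad k_n=\frac{c_n}{8(n-1)}.\tag{6.2}$$

We claim that for $r=e^{-t}\le1$,
$$\big\|r^{-2}(u-p_t)(r\,\cdot)\big\|_{C^{2,1/2}(\overline B_1\setminus B_{1/2})}\le C.\tag{6.3}$$
The term $h-h(0)$ satisfies this bound because $h$ is even. Since $\mu$ is even, the rest of $U-U(0)$ equals
$$\frac12\int\Big[\tfrac12\Phi(y+x)+\tfrac12\Phi(y-x)-\Phi(y)\Big]d\mu(y).$$
The contributions of $|y|\le4r$ to this integral and to $p_t$ satisfy the bound, by scaling, (6.1) and (P). For $|y|>4r$ and $|x|\le r$, the bracket minus $\frac12x\cdot D^2\Phi(y)x$ has $x$-derivatives of order $k\le3$ bounded by $Cr^{4-k}|y|^{-n}$. Since $\int_{|y|>4r}|y|^{-n}d\mu\le Cr^{-2}$, the claim follows.

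Consequently,
$$u=r^2\big(a(t)-b(t)\vartheta^2+w(t,\vartheta)\big),\qquad|w|\le C.\tag{6.4}$$
For $\vartheta\in I_1$ we also have $|w_\vartheta|+|w_{\vartheta\vartheta}|\le C$, and $w,w_\vartheta$ are $C$-Lipschitz in $t$.

### Step 2: a fixed point

Let $\hat b=\max(b,N)$, and let $\hat\gamma$ be the point of $[\frac1{2n},\frac45]$ nearest to $a/\hat b$. Put
$$H(t,\vartheta)=\hat b\,(\hat\gamma-\vartheta^2)+w(t,\vartheta).$$
For large $N$ we have $-H_\vartheta\asymp\hat b$ on $I_1$. The function $H(t,\cdot)$ has exactly one zero $\hat g(t)$ in $[0,1]$. It satisfies $\hat g^2=\hat\gamma+O(1/\hat b)$, so $\hat g\in I_0$. Define
$$\hat m(t)=\frac{2|S^{n-2}|\,j(\hat g(t))}{|H_\vartheta(t,\hat g(t))|}\asymp\frac1{\hat b(t)}.\tag{6.5}$$
For large $N$, the map $(g,m)\mapsto(\hat g,\hat m)$ sends $\mathcal K$ into itself. Its image is equi-Lipschitz, hence relatively compact.

The map is also continuous. Indeed, convergence in $\mathcal K$ implies weak convergence of the measures and locally uniform convergence of $a$ and $b$. By (6.1), the potentials $\Phi*\mu$ converge pointwise. The uniform Hölder bounds then give convergence of $u$ in $C^2_{\rm loc}(\overline B_1\setminus\{0\})$.

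The Schauder–Tychonoff theorem provides a fixed point $(g,m)$, which we use from now on.

### Step 3: the truncations are inactive

Put $\gamma=a/b$. Consider the maximal interval starting at $t=0$ on which $b>N$ and $\frac1{2n}<\gamma<\frac45$. On this interval $g^2=\gamma+O(1/b)$, so (6.2) gives
$$\dot\gamma=\frac{k_nm}b\big(\Pi(\gamma)+O(1/b)\big),\qquad\Pi(\gamma)=1+2(n-2)\gamma-n(n-2)\gamma^2.\tag{6.6}$$
We have $\gamma(0)=1/n$, $\Pi(1/n)>0$ and $\Pi(3/4)<0$. For large $N$, $\gamma$ therefore stays in $[\frac1n,\frac34]$. Since $a$ is increasing, $b\ge\frac43N$. So the maximal interval is $[0,\infty)$, and $u=r^2H$.

Now (6.2) and (6.5) give $\dot a\asymp1/a$. Hence $a^2\asymp b^2\asymp N^2+t$ and $\int_0^\infty(m/b)\,dt=\infty$. The only positive zero of $\Pi$ is $\gamma_n$, with $\Pi>0$ on $[0,\gamma_n)$ and $\Pi<0$ beyond it. So (6.6) forces $\gamma\to\gamma_n$.

By (6.2) and (6.5), $a\dot a$ then tends to a positive limit depending only on $n$. Thus $b/\sqrt t\to b_n>0$, and (6.4) gives the expansion in Theorem C. By (6.3),
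$$\Delta u=2b(n\gamma-1)+O(1)\to\infty\qquad\text{as }x\to0,$$
and $u\in H^2(B_1)\cap C^1(B_1)$. Since $H_\vartheta\ne0$ at the zeros of $H$, we have $Z=\{0\}$. Finally, $u-u_0\in H^1_0(B_1)$ for the harmonic polynomial
$$u_0=N(|x|^2-nx_n^2)-U(0).$$

### Step 4: minimality

Let $\phi\in H^2\cap H^1_0(B_1)$. Fix $(r,\omega,\pm)$, and regard
$$F=\frac u{br^2},\qquad\varphi=\frac\phi{br^2}$$
as functions of $\vartheta$. For almost every such arc, $\varphi\in H^2(I_1)\subset C^1(I_1)$. On $I_1$ we have $-F'\asymp1$ and $|F''|\le C$. Outside $I_1$ we have $|F|\ge c$. The zero $g=g(t)$ of $F$ lies in $I_0$. We claim that
$$\Big|\int_0^1\big(1_{\{F+\varphi>0\}}-1_{\{F>0\}}\big)j\,d\vartheta-\frac{j(g)\varphi(g)}{|F'(g)|}\Big|\le C\|\varphi\|_{C^1(I_1)}^2+C\int_0^1\varphi^2j\,d\vartheta.\tag{6.7}$$
Outside $I_1$, the difference of the indicators is at most $C\varphi^2$ in absolute value. For the part inside $I_1$, put $\epsilon=\|\varphi\|_{C^1(I_1)}$. If $\epsilon$ exceeds a small fixed constant, the estimate is trivial. Otherwise $F+\varphi$ is decreasing on $I_1$, and its zero is $g+\varphi(g)/|F'(g)|+O(\epsilon^2)$. This proves (6.7).

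Multiply (6.7) by $r^{n-1}$ and integrate over the arcs. By (6.5), the linear term becomes $\int\phi\,d\mu$, where $\phi$ is evaluated through its continuous representative on each arc. Since $b\ge N$, the one-dimensional Sobolev inequality gives
$$\Big||\{u+\phi>0\}|-|\{u>0\}|-\int\phi\,d\mu\Big|\le\frac C{N^2}\int_{B_1}\Big(\frac{\phi^2}{|x|^4}+\frac{|\nabla\phi|^2}{|x|^2}+|D^2\phi|^2\Big).$$
Because $n\ge5$, the Hardy and Rellich inequalities bound the last integral by $C\|\phi\|_{H^2}^2$, and this is at most $C\int|\Delta\phi|^2$.

If $\phi$ is smooth up to the boundary and vanishes there, the definition of $U$ gives
$$2\int\Delta u\,\Delta\phi=-\int\phi\,d\mu .$$
This identity extends to $H^2\cap H^1_0$ by density, since
$$\int|\phi|\,d\mu\le C\int_{B_1}\big(|x|^{-2}|\phi|+|x|^{-1}|\nabla\phi|\big)\le C\|\phi\|_{H^1}.$$
Altogether,
$$J(u+\phi)-J(u)\ge(1-CN^{-2})\int|\Delta\phi|^2 .$$
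For large $N$, $u$ is therefore the unique Navier minimizer. ∎

## 7. Proof of Corollary D

We have $0\le\mathcal B_\varepsilon\le1_{(0,\infty)}$. Hence $J_\varepsilon(u^\varepsilon)\le J(v)$ for every competitor $v$, and the $u^\varepsilon$ are bounded in $H^2$. Along any sequence $\varepsilon\to0$, a subsequence converges weakly and almost everywhere to some $u$. By lower semicontinuity and Fatou's lemma, $J(u)\le\liminf J_\varepsilon(u^\varepsilon)$. Thus $u$ is a Navier minimizer of $J$, as in [DKV2]. Case 1 of Lemma 2.1 holds for $J_\varepsilon$ with the same proof, so the convergence is also in $C^1_{\rm loc}$.

Let $n\le4$. Since $u_0\notin H_0^1$, we have $u\not\equiv0$, so $Z=\emptyset$ by Theorem B. Every point of $\Omega$ is therefore the centre of a ball $B$ on which, for some $a>0$ and all small $\varepsilon$ in the subsequence, either $|u^\varepsilon|\ge a$ or $\partial_\omega u^\varepsilon\ge a$ for a fixed unit vector $\omega$.

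In the first case, $u^\varepsilon$ is biharmonic in $B$. In the second case, the nonnegative function $-2\Delta^2u^\varepsilon=\mathcal B_\varepsilon'(u^\varepsilon)$ has integral at most $1/a$ along each chord of $B$ parallel to $\omega$. Its mass in $B\cap B_\rho(x)$ is then at most $C\rho^{n-1}/a$. Estimate (P), applied after adding dummy variables, and interior estimates for the biharmonic remainder bound $u^\varepsilon$ in $C^{2,\alpha}$ on smaller balls. The sequence was arbitrary, so part 1 follows.

For part 2, uniqueness forces every limit to be the minimizer of Theorem C. Its Laplacian is unbounded on $B_r$, so no subsequence of $\Delta u^\varepsilon$ can be bounded in $L^\infty(B_r)$. ∎
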